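\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\se}{\mathsf e}
\newcommand{\bu}{\mathsf b}
\newcommand{\su}{\mathsf s}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title[Convergence rates for the Ambrosio-Tortorelli approximation]{Convergence rates for the Ambrosio-Tortorelli approximation and its finite-difference discretisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

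\begin{abstract}
We prove error estimates for the Ambrosio-Tortorelli approximation of the Mumford-Shah problem with merely bounded data. If $\e$ is the elliptic parameter and $\delta$ the mesh-size of the finite-difference scheme, the error in the minimum value is $O(\e^\alpha+\delta/\e)$ in every dimension, for some $\alpha>0$. In the plane we find the exact leading term: the approximate minimum lies below the true one by $\frac{5N}{2\pi}\e|\log\e|$, up to $o(\e|\log\e|)+O(\delta/\e)$, where $N$ is the largest number of crack tips of a Mumford-Shah minimiser. The proofs rest on a partial regularity theory for phase-field minimisers which is uniform in $\e$.
\end{abstract}
\maketitle

{\small\noindent{\bf Keywords}: Ambrosio-Tortorelli functional, Mumford-Shah functional, finite differences, error estimates, excess decay, crack tips.

\noindent{\it Mathematics Subject Classification:} 49J45, 49M25, 49N60, 49Q20, 65N15.}

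\section{Introduction}

In the model of Mumford and Shah \cite{MS} an image $g\in L^\infty(\Omega)$ is segmented by solving
\begin{equation}\label{MSprob}
m:=\min\{M\!S(u)+\F(u)\colon u\in SBV(\Omega)\},
\end{equation}
where, for a bounded weight $a\ge0$,
\[
M\!S(u):=\int_\Omega|\nabla u|^2dx+\HH^{n-1}(S_u),\qquad \F(u):=\int_\Omega a|u-g|^2dx .
\]
The same energy governs anti-plane brittle fracture \cite{BFM}. In computations $M\!S$ is usually replaced by the functional of Ambrosio and Tortorelli \cite{AT1,AT2},
\[
AT_\e(u,v):=\int_\Omega v^2|\nabla u|^2dx+\frac12\int_\Omega\Big(\frac{(1-v)^2}{\e}+\e|\nabla v|^2\Big)dx,
\]
which is then discretised on a mesh of size $\delta$.

This procedure is justified by $\Gamma$-convergence. Bellettini and Coscia \cite{BC} proved that finite elements converge to $M\!S$ when $\delta\ll\e$. For finite differences, Bach, Braides and Zeppieri \cite{BBZ} treated all scaling regimes: the limit is $M\!S$ if $\delta\ll\e$, it depends on the lattice if $\delta\sim\e$, and it forbids jumps if $\delta\gg\e$. Their analysis was completed for $n\geq3$ and extended to random lattices in \cite{BCR}, and carried over to linearised elasticity in \cite{CSS}. Critical points are studied in \cite{BMR,BRR}.

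These results identify a limit, but they do not say how far from it a computation with given $\e$ and $\delta$ is, nor how $\e$ should be chosen on a given mesh. The available information comes from one-dimensional profiles, which predict a relative error of about $\delta/(2\e)$ in the surface energy \cite{BFM,BBZ}, and from numerical experiments \cite{MVB,LHKB,Fr}. For the Modica-Mortola functional higher-order expansions are known (see \emph{e.g.} \cite{LM}). For $AT_\e$ in dimension $n\ge2$, to our knowledge, no rate of convergence has been proved. The obstacle is the lower bound: a diffuse crack of unknown geometry must be turned into a sharp one, with the exact constant in front of both energy terms.

In this paper we prove that in every dimension, and for all bounded data, the minimum $m_{\e,\delta}$ of the scheme of \cite{BBZ} satisfies
\begin{equation}\label{i:1}
|m_{\e,\delta}-m|\le C\Big(\e^\alpha+\frac\delta\e\Big),\qquad\alpha=\alpha(n)>0 .
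\end{equation}
For $n=2$ we obtain the expansion
\begin{equation}\label{i:2}
m_{\e,\delta}=m-\frac{5N}{2\pi}\,\e|\log\e|+o(\e|\log\e|)+O\Big(\frac\delta\e\Big),
\end{equation}
where $N$ is the largest number of crack tips of a solution of \eqref{MSprob}. The same results hold for $AT_\e$ itself, without the term $\delta/\e$. Thus the elliptic approximation is in general not of first order. Its leading error is a universal amount per crack tip, and it selects the minimisers with the most tips. On a given planar mesh the two errors balance for $\e\sim(\delta/|\log\delta|)^{1/2}$, with total error $O((\delta|\log\delta|)^{1/2})$.

The proof of \eqref{i:2} uses the classification of planar global minimisers, recently completed by Deangelis \cite{Dea} in his solution of the Mumford-Shah conjecture (see also \cite{OAI}). The proof of \eqref{i:1} does not. We do not determine the best exponent for $n\ge3$, and we only treat boxes and tori.

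\smallskip
We now describe the three parts of the argument.

\emph{A cone-valued problem.} The gradient terms of $AT_\e$ are the Dirichlet energy of $(u,v)$, seen as a map into a cone of non-positive curvature. The analogous observation for Ericksen's model of liquid crystals is due to Lin \cite{Lin}. Interpolating along geodesics of the cone bounds the continuum energy by the discrete one. As noted in \cite{BBZ}, the usual interpolations give no such inequality.

\emph{Regularity uniform in $\e$.} We prove density bounds and compactness of blow-ups, following De Giorgi, Carriero and Leaci \cite{DCL} and Bonnet \cite{Bon}. We then prove an excess-decay theorem which is valid down to the scale $\e$. It is a phase-field counterpart of the theorem of Ambrosio, Fusco and Pallara \cite{AFP97}, and is obtained by De Giorgi's harmonic approximation. Related notions of excess appear for the Allen-Cahn equation in \cite{Wang,FLS}. A porosity argument, as in \cite{Rig,MaSo,DPF}, shows that the non-flat part of the diffuse crack is algebraically small, and \eqref{i:1} follows.

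\emph{Closing the crack.} In the plane we close the diffuse crack by pushing its two sides together by a random amount, whose law is given by the optimal profile. Near a tip $|\nabla u|^2\approx1/(2\pi r)$, and the cost is
\[
2\e\int|\nabla u|^4dx+\frac32\e\int_{S_u}\big(|\nabla u^+|^2+|\nabla u^-|^2\big)d\HH^1\approx\Big(\frac1\pi+\frac3{2\pi}\Big)\e\int_\e^1\frac{dr}r .
\]

\smallskip
Section \ref{s:set} contains the statements and Section \ref{s:cone} the reduction to the cone-valued problem. The regularity theory occupies Sections \ref{s:comp} and \ref{s:reg}. We prove \eqref{i:1} in Section \ref{s:n} and \eqref{i:2} in Section \ref{s:2}. Section \ref{s:last} deals with the minimisers and with the optimality of the estimates.

\section{Setting of the problem and statement of the main results}\label{s:set}

\noindent{\bf Notation.} We refer to \cite{AFP} for $SBV$ functions. We write $x=(x',x_n)$, and $B_r$, $B_r'$ for balls in $\R^n$ and $\R^{n-1}$. The optimal profile is $q(t):=1-e^{-t}$. The bulk, surface and total energy densities are
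\[
\bu:=v^2|\nabla u|^2,\qquad\su:=\frac{(1-v)^2}{2\e}+\frac\e2|\nabla v|^2,\qquad\se:=\bu+\su,
\]
and $AT_\e(U,A):=\int_A\se\,dx$ for $U=(u,v)$.

\smallskip
\noindent{\bf Setting.} Let $n\ge2$ and let $\Omega$ be a box $\prod_k(0,L_k)$ or the corresponding flat torus. The data are measurable, with $0\le a\le M$ and $|g|\le M$. By truncation we only consider minimisers with $|u|\le M$. For $\eta\ge0$ set
\[
m_\e^\eta:=\inf\Big\{AT_\e(u,v)+\eta\int_\Omega|\nabla u|^2dx+\F(u)\colon u,v\in W^{1,2}(\Omega),\ 0\le v\le1\Big\}.
\]
If all $L_k/\delta$ are integers, we divide $\Omega$ into cubes of side $\delta$, call $\Omega_\delta$ the set of their centres, and identify functions on $\Omega_\delta$ with piecewise-constant functions. The functional of \cite{BBZ} is
\[
E_{\e,\delta}(u,v):=\sum_{\{i,j\}}\delta^{n-2}\Big(\frac{(v^i)^2+(v^j)^2}2|u^i-u^j|^2+\frac\e2|v^i-v^j|^2\Big)+\sum_{i\in\Omega_\delta}\delta^n\frac{(1-v^i)^2}{2\e},
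\]
where the first sum runs over unordered pairs of nearest neighbours. We set
\[
m_{\e,\delta}:=\min\{E_{\e,\delta}(u,v)+\F(u)\colon 0\le v\le1\}.
\]
For $a=1$ the fidelity term of \cite{BBZ} differs from $\F$ by a constant, so that the minimisers are the same.

\begin{theorem}[Error estimate]\label{t:A}
There are $\alpha=\alpha(n)>0$ and $C=C(\Omega,M)$ such that, for all $\e\in(0,1)$ and all $\eta,\delta$ as above,
\[
|m^\eta_\e-m|\le C\big(\e^\alpha+\sqrt{\eta/\e}\,\big),\qquad|m_{\e,\delta}-m|\le C\big(\e^\alpha+\delta/\e\big).
\]
\end{theorem}

For $n=2$ we call $p$ a \emph{crack tip} of a minimiser $u$ of \eqref{MSprob} if all limits of $r^{-1/2}u(p+r\,\cdot)$ as $r\to0$ are, up to additive constants, rotations and sign, equal to
\begin{equation}\label{tip}
\sqrt{2r/\pi}\,\sin(\theta/2),\qquad r>0,\ |\theta|<\pi .
\end{equation}

\begin{theorem}[Asymptotic expansion in the plane]\label{t:B}
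Let $n=2$ and let $N$ be the supremum of the number of crack tips over all minimisers of \eqref{MSprob}. Then $N<+\infty$ and, as $\e\to0$,
\begin{align*}
m^\eta_\e&=m-\Big(\frac{5N}{2\pi}+o(1)\Big)\e|\log\e|+O\big(\sqrt{\eta/\e}\,\big),\\
m_{\e,\delta}&=m-\Big(\frac{5N}{2\pi}+o(1)\Big)\e|\log\e|+O(\delta/\e),
\end{align*}
uniformly in $\eta$ and $\delta$.
\end{theorem}

\begin{corollary}[Minimisers]\label{c:C}
Let $(u_{\e,\delta},v_{\e,\delta})$ attain $m_{\e,\delta}$.

$(i)$ There is $w\in SBV(\Omega)$ with $M\!S(w)+\F(w)+\|w-u_{\e,\delta}\|_{L^2}^2\le m+C(\e^\alpha+\delta/\e)$.

$(ii)$ If $n=2$ and $\delta=O(\e^2)$, every $L^2$-limit point of $u_{\e,\delta}$ as $\e\to0$ is a minimiser of \eqref{MSprob} with exactly $N$ crack tips.
\end{corollary}

\begin{rem}[Reductions]
Even reflection turns a box into a torus and multiplies all minimum values by $2^n$. A minimiser on this torus restricts to a minimiser on each copy of the box, and can be reflected again. Since \eqref{tip} is not even with respect to any line, no tip lies on a line of reflection, so that for $n=2$ the number $N$ is multiplied by $4$ too. From now on $\Omega$ is a torus.

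The statements are invariant under the dilation which multiplies $x,\e,\delta$ by $L$, $u$ and $g$ by $\sqrt L$, and $a$ by $L^{-2}$. We may thus assume that the periods are large and that $a|t-g|\le1$ and $a|t-g|^2\le1$ for $|t|\le M$. The constants $c,C$ in local estimates then depend only on $n$. All the minimum values lie in $[0,\F(0)]$, so we may also assume that $\e$, $\delta/\e$ and $\eta/\e$ are small.
\end{rem}

\section{Reduction to a cone-valued problem}\label{s:cone}

Let $\C$ be $\R\times[0,+\infty)$, with $\{v=0\}$ collapsed to a point and with the distance
\[
d_\C(U,U')^2:=|v-v'|^2+2vv'(1-\cos\vartheta),\qquad\vartheta:=\min\big\{\pi,\sqrt{2/\e}\,|u-u'|\big\}.
\]
This is the Euclidean cone over a line, hence a CAT(0) space \cite[Theorem II.3.14]{BH}. We call $U=(u,v)$ \emph{admissible} if $u$ is bounded, $0\le v\le1$, and $v,uv\in W^{1,2}$. The set $\{|u|\le M,\,v\le1\}$ is convex in $\C$, and $(v,uv)$ maps it onto a triangle in a bi-Lipschitz way. So admissible pairs are Sobolev maps into $\C$, with $|\partial_kU|^2=|\partial_kv|^2+\frac2\e v^2|\partial_ku|^2$, and
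\[
\se=\frac\e2|\nabla U|^2+\frac{(1-v)^2}{2\e}.
\]
Let $\hat U=[U,U']_t$, $t\in[0,1]$, be the geodesic from $U$ to $U'$, and set
\[
\Delta(U,U'):=|v-v'|^2+\min\{v,v'\}\vartheta^2\ \ge\ d_\C(U,U')^2 .
\]
If $U,U'$ are admissible and $t=t(x)$ is Lipschitz, then $\hat U$ is admissible and
\begin{equation}\label{conv}
\begin{split}
|\partial_k\hat U|&\le(1-t)|\partial_kU|+t|\partial_kU'|+|\partial_kt|\,d_\C(U,U'),\\
(1-\hat v)^2&\le(1-t)(1-v)^2+t(1-v')^2+2\Delta(U,U').
\end{split}
\end{equation}
The first inequality is the convexity of the distance. For the second, let $\bar v=(1-t)v+tv'$. Then $\bar v^2-\hat v^2=2t(1-t)vv'(1-\cos\vartheta)$, so that $0\le\bar v-\hat v\le\min\{v,v'\}\vartheta^2$.

We shall work with the auxiliary problem
\begin{equation}\label{aux}
\tilde m_\e:=\min\Big\{AT_\e(u,v)+\int_\Omega av^2|u-g|^2dx\colon(u,v)\text{ admissible}\Big\}.
\end{equation}
The minimum exists by the direct method in the variables $(v,uv)$.

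\begin{prop}\label{p:red}
$(i)$ We have $\tilde m_\e\le m^\eta_\e$ and $\tilde m_\e\le m_{\e,\delta}+C\delta/\e$.

$(ii)$ Let $u$ minimise \eqref{MSprob}, let $v\colon\Omega\to[0,1]$ be $C/\e$-Lipschitz with $v=0$ on $S_u$, and let $A:=AT_\e(u,v)+\F(u)\le C$. Then $m^\eta_\e\le A+C\sqrt{\eta/\e}$ and $m_{\e,\delta}\le A+C\delta/\e$.
\end{prop}

\begin{proof}
$(i)$ The first inequality is obvious. Let $U=(u,v)$ attain $m_{\e,\delta}$. Since $2v^iv^j(1-\cos\vartheta)\le\frac12((v^i)^2+(v^j)^2)\vartheta^2$, the term of $E_{\e,\delta}$ associated with $\{i,j\}$ is at least $\frac\e2\delta^{n-2}d_\C(U^i,U^j)^2$.

On each cube with vertices in $\Omega_\delta$ define $\hat U$ by geodesic interpolation, successively in $x_1,\dots,x_n$. The definitions agree on common faces. By convexity of the distance, $\delta|\partial_k\hat U|$ is at most the multilinear interpolation of the numbers $d_\C(U^i,U^j)$ on the edges parallel to $e_k$. By Jensen's inequality, $\frac\e2\int|\nabla\hat U|^2$ does not exceed the first sum in $E_{\e,\delta}$.

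Moreover $\|d_\C(\hat U,U)\|_{L^2}\le C\delta/\sqrt\e$, where $U$ is regarded as piecewise constant. The functions $v$ and $v(u-g)$ are $C$-Lipschitz for $d_\C$, and $\|1-v\|_{L^2}\le C\sqrt\e$. Hence the potential and the fidelity term increase by at most $C\delta/\e$.

$(ii)$ Let $\kappa=C\delta/\e$ with $C$ large and $T(t):=(t-\kappa)_+/(1-\kappa)$. Let $u^i$ be the mean of $u$ on the cube $Q_i$ centred at $i$, and let $v^i$ be $T$ of the mean of $v$. For neighbours $i,j$ we have $(1-\kappa)\max\{v^i,v^j\}\le\inf_{Q_i\cup Q_j}v$. So Jensen's inequality bounds the discrete energy by $(1-\kappa)^{-2}AT_\e(u,v)$, while $\F$ changes by at most $C\delta|Du|(\Omega)\le C\delta$.

In the same way, $T(v)$ and the mollification of $u$ at a scale $s$ give $m_\e^\eta\le A+Cs/\e+C\eta/s$. We optimise in $s$.
\end{proof}

\begin{lemma}[Gluing]\label{l:glue}
Let $U,U'$ be admissible on an annulus $A$ of width $s\ge8\e$, and let $z$ be a $2$-Lipschitz function of $(u,u')$. There is an admissible $\hat U$, equal to $U'$ on the inner and to $U$ on the outer sphere, with
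\[
AT_\e(\hat U,A)\le C\Big(AT_\e(U,A)+AT_\e(U',A)+\frac1{s^2}\int_{A\cap\{v>3/4\}}z^2dx+\frac1s|A\cap\{z\ne u-u'\}|\Big).
\]
\end{lemma}

\begin{proof}
Let $v''=(4\min\{v,v'\}-3)_+$ and divide $A$ into four annuli of equal width. In the first we pass linearly from $(u',v')$ to $(u',v'')$, in the second from $(u',v'')$ to $(u'+z,v'')$, and in the fourth from $(u,v'')$ to $(u,v)$. The third contains an annulus of width $\e$ which carries at most a fraction $C\e/s$ of the set $\{z\ne u-u'\}$. There we pass from $(u'+z,v'')$ to $(u,v'')$ along geodesics, and we use \eqref{conv} with $\Delta\le C$.
\end{proof}

\section{Density bounds and compactness}\label{s:comp}

From now on $U=(u,v)$ minimises \eqref{aux}. We set
\[
K:=\{v\le1/2\},\qquad d:=\dist(\cdot,K),\qquad\Theta(x,r):=r^{1-n}AT_\e(U,B_r(x)).
\]
The \emph{rescaling} of $U$ at $(x,r)$ is $U^{x,r}:=(r^{-1/2}u(x+r\,\cdot),v(x+r\,\cdot))$. If $U'$ is admissible and equals $U^{x,r}$ outside $A$, then
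\begin{equation}\label{am}
AT_{\e/r}(U^{x,r},A)\le AT_{\e/r}(U',A)+r|A| .
\end{equation}
Here and below the first component of a competitor is tacitly truncated at $\pm M/\sqrt r$.

\begin{lemma}\label{l:basic}
We have $\Theta(x,r)\le C$ for $\e\le r\le1$, and $d_\C(U(x),U(y))\le C(|x-y|/\e)^{1/2}$. In the open set $\{v>0\}$,
\begin{equation}\label{EL}
\operatorname{div}(v^2\nabla u)=av^2(u-g),\qquad \e^2\operatorname{div}\nabla v+1-v=2\e v\big(|\nabla u|^2+a|u-g|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
For the first claim let $\psi=\min\{1,\dist(\cdot,\partial B_r(x))/\e\}$, and compare $U$ with the pair equal to $(0,\psi)$ in $B_r(x)$ and to $(u,\min\{v,\psi\})$ outside.

For the second, rescale so that $\e=1$. For $s\le1$ let $H$ minimise $\int_{B_s}|\nabla H|^2$ among maps into $\C$ with the trace of $U$. By \cite[Theorems 2.2 and 2.4.6]{KS}, $H$ exists and $\sup_{B_{s/2}}|\nabla H|^2\le C(n)s^{-n}\int_{B_s}|\nabla H|^2$. Comparing $H$ with $[U,H]_{1/2}$, and then $U$ with $H$, we get
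\[
\frac12\int_{B_s}(|\nabla U|-|\nabla H|)^2\le\int_{B_s}\big(|\nabla U|^2-|\nabla H|^2\big)\le Cs^n .
\]
Thus $\int_{B_t}|\nabla U|^2\le C(t/s)^n\int_{B_s}|\nabla U|^2+Cs^n$ for $t\le s$. The usual iteration gives $\int_{B_t}|\nabla U|^2\le Ct^{n-1}$, and Morrey's lemma applies. Finally, \eqref{EL} are the Euler-Lagrange equations; the constraint $v\le1$ is inactive by truncation.
\end{proof}

We shall need the pointwise estimates
\begin{equation}\label{pt}
|\nabla u(x)|^2\le CA,\quad(1-v+\e|\nabla v|)(x)\le C(e^{-cr/\e}+\e A),\quad A:=1+r^{-n}\int_{B_r(x)}\bu .
\end{equation}
They hold if $c\e\le r\le1$, $v>1/4$ in $B_r(x)$ and $[v]_{C^{1/2}(B_r(x))}\le Cr^{-1/2}$. Indeed, Schauder theory for the first equation in \eqref{EL} then bounds $\nabla u$ in $C^{1/4}(B_{r/2}(x))$, and an exponential barrier and the interior gradient estimate apply to the second. In particular, by Lemma \ref{l:basic}, they hold with $r=\e$ at every $x\notin K$.

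\begin{lemma}[Clearing out]\label{l:clear}
There is $\tau_0>0$ such that, if $\e\le r\le\tau_0$ and $\Theta(x,r)\le\tau_0$, then $B_{r/2}(x)\cap K=\emptyset$ and $[v]_{C^{1/2}(B_{r/2}(x))}\le Cr^{-1/2}$.
\end{lemma}

\begin{proof}
{\bf Step 1:} there are $\tau,C$ such that $\Theta(x,r/16)\le\frac18\Theta(x,r)+Cr$ whenever $r\leq1$ and $\Theta(x,r)+\e/r\le\tau$.

Otherwise there are rescalings $U_k$, with parameters $\e_k\to0$ and energies $\Theta_k\to0$ in $B_1$, which violate the inequality and have $r_k=o(\Theta_k)$. By the coarea formula there is $t_k\in(\frac12,\frac34)$ such that $\tilde u_k:=u_k1_{\{v_k>t_k\}}$ has a jump set of measure at most $C\Theta_k$. We apply the Poincar\'e inequality in $SBV$ \cite[Theorem 4.14 and Proposition 7.5]{AFP}. It gives truncations $T_k$ and constants $\lambda_k$ such that, along a subsequence,
\[
\Theta_k^{-1/2}(T_k\tilde u_k-\lambda_k)\to w\in W^{1,2}(B_1)\ \text{ in }L^2,\qquad|\{T_k\tilde u_k\ne\tilde u_k\}|\le C\Theta_k^{n/(n-1)}.
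\]
Since $|\{v_k\le3/4\}|\le C\e_k\Theta_k$, we also have $|\{T_ku_k\ne u_k\}|=o(\Theta_k)$. The weak limit $\mu$ of $\se_k/\Theta_k$ satisfies $\mu\ge|\nabla w|^2dx$.

Let $\mu(\partial B_s)=0$ and $\hat w-w\in W^{1,2}_0(B_s)$. We glue $(u',v')=(\lambda_k+\Theta_k^{1/2}\hat w,1)$ to $U_k$ in a thin annulus outside $B_s$, using Lemma \ref{l:glue} with $z=T_ku_k-u'$. By \eqref{am} we get $\mu(B_s)\le\int_{B_s}|\nabla\hat w|^2$. So $w$ is harmonic, $\mu=|\nabla w|^2dx$, and $\mu(\overline B_{1/16})\le16^{-n}$. This is a contradiction.

{\bf Step 2:} conclusion. Iterating Step 1 we get $\Theta(y,\e/8)\le C\tau_0(\e/r)^{1/2}$ for $y\in B_{3r/4}(x)$. For small $\tau_0$, Lemma \ref{l:basic} gives $v(y)>1/2$, and \eqref{pt} at the scale $c\e$ gives $\e|\nabla u(y)|^2\le C(\e/r)^{1/2}$. By the second equation in \eqref{EL}, $1-v+\e|\nabla v|\le C(\e/r)^{1/2}$ in $B_{r/2}(x)$. This implies the H\"older bound.
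\end{proof}

It follows that, for $\e\le t\le r\le1$,
\begin{equation}\label{ahl}
c\le\Theta(x,r)\le C\quad\text{if }x\in K,\qquad|\{d<t\}\cap B_r(y)|\le Ctr^{n-1}\quad\text{for all }y.
\end{equation}

Jumps may become infinite under rescaling, and we record this by a label. Let $w$ be real-valued and $\ell$ be $\mathbb N$-valued. Suppose that $\psi(w)1_{\{\ell=j\}}\in SBV_{\rm loc}$ for all $j$ and all compactly supported Lipschitz functions $\psi$. We then write $J(w,\ell)$ for the $\HH^{n-1}$-essential union of the jump sets of these functions.

Recall that a pair $(u,K)$, with $K\subset\R^n$ closed, is a \emph{global minimiser} \cite{Bon} if it minimises $\int|\nabla u|^2+\HH^{n-1}(K)$ among compact perturbations $(w,K')$ such that $K'$ separates all pairs of points outside a large ball which are separated by $K$.

\begin{prop}[Blow-up limits]\label{p:blow}
Let $U_k$ be rescalings of minimisers at scales $r_k\to0$, with rescaled parameters $\e_k\to0$, and let $K_k=\{v_k\le1/2\}$. Along a subsequence there are a closed set $K_\infty$, constants $\lambda_{j,k}$, and on $\R^n\setminus K_\infty$ a harmonic function $u_\infty$ and a locally constant label $\ell$, such that:

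$(i)$ $K_k\to K_\infty$ locally in the Hausdorff sense, and $u_k-\lambda_{\ell,k}\to u_\infty$ in $C^1_{\rm loc}(\R^n\setminus K_\infty)$;

$(ii)$ $\bu_k\to|\nabla u_\infty|^2$ in $L^1_{\rm loc}$, and $\su_k\,dx\rightharpoonup\HH^{n-1}\llcorner K_\infty$, a measure with support $K_\infty$;

$(iii)$ $K_\infty=J(u_\infty,\ell)$ up to a null set; in particular $K_\infty$ is rectifiable;

$(iv)$ $(u_\infty,K_\infty)$ is a global minimiser.
\end{prop}

\begin{proof}
{\bf Step 1:} the limit. Let $\se_k\,dx\rightharpoonup\mu$, and let $K_\infty$ be the set of points $x$ with $\mu(\overline B_s(x))\ge\tau_0s^{n-1}$ for all $s$. It is closed and has locally finite $\HH^{n-1}$-measure. Lemma \ref{l:clear} applies near every other point. So all limit points of $K_k$ lie in $K_\infty$, and $\nabla u_k$ is locally compact in $C^0$ off $K_\infty$.

Pick a point in each component of $\R^n\setminus K_\infty$. Along a subsequence, the differences of the values of $u_k$ at these points converge in $[-\infty,+\infty]$. We give two components the same label when the limit is finite. This defines $\ell$, $\lambda_{j,k}$ and $u_\infty$, which is harmonic by \eqref{EL}.

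{\bf Step 2:} lower bound. The compactness and the liminf inequality of \cite{AT2} hold for admissible pairs. Indeed one may replace $(u,v)$ by the Sobolev pair $(u\min\{1,v/\kappa\},(v-\kappa)_+/(1-\kappa))$ and let $\kappa\to0$. We apply them to $\psi(u_k-\lambda_{j,k})\to\psi(u_\infty)1_{\{\ell=j\}}$, multiplied by arbitrarily small constants. Thus the limit of $\su_k\,dx$ is at least $\HH^{n-1}\llcorner J(u_\infty,\ell)$. By Step 1, the limit of $\bu_k\,dx$ is at least $|\nabla u_\infty|^2dx$.

{\bf Step 3:} if $B$ is a ball with $\mu(\partial B)=0$ and $(w,\ell')=(u_\infty,\ell)$ outside a compact subset of $B$, then
\begin{equation}\label{ub}
\mu(B)\le\int_B|\nabla w|^2dx+\HH^{n-1}(J(w,\ell')\cap B).
\end{equation}
For $T\in\mathbb N$ choose compactly supported $1$-Lipschitz functions $\psi_j$ with $\psi_j(t)=t+4jT$ for $|t|\le T$. Let $(\tilde w_k,\tilde v_k)$ be a recovery sequence \cite{AT2} for $\sum_{j=1}^T\psi_j(w)1_{\{\ell'=j\}}$ on a larger ball.

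For $1\le j<T$ take $t_j\in4jT+(\frac32T,\frac52T)$, and multiply $\tilde v_k$ by $\min\{1,\e_k^{-1}\min_j|\tilde w_k-t_j|\}$. This raises the energy density by at most $C(1+\tilde\se_k)/\e_k$, and only where $\min_j|\tilde w_k-t_j|<\e_k$. Averaging over the $t_j$, we find levels for which the cost is at most $C/T$. The new phase field vanishes on $\{\tilde w_k=t_j\}$. So, at no further cost, we may replace $\tilde w_k$ by $w_k:=\tilde w_k-4jT+\lambda_{j,k}$ on $\{t_{j-1}<\tilde w_k<t_j\}$, where $t_0=-\infty$ and $t_T=+\infty$.

Outside $B$ we have $w_k-u_k\to0$ in measure on $\{\ell\le T,\,|u_\infty|\le T\}$. We glue the new pair to $U_k$ in an annulus outside $B$, with $z$ the truncation of $u_k-w_k$ at $\pm1$. Then \eqref{ub} follows from \eqref{am} by letting $k\to+\infty$, then $T\to+\infty$, and then the width of the annulus tend to zero.

{\bf Step 4:} conclusion. With $(w,\ell')=(u_\infty,\ell)$ we see that both inequalities of Step 2 are equalities. Hence $\mu$ has zero $(n-1)$-density at $\HH^{n-1}$-a.e.\ point outside $J(u_\infty,\ell)$. This gives $(iii)$ and, by Scheff\'e's lemma, the convergences in $(ii)$.

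If $\HH^{n-1}(K_\infty\cap B)=0$, then $u_\infty$ is harmonic in $B$ by \eqref{ub}, and so $K_\infty\cap B=\emptyset$. This is the case if $B$ misses infinitely many $K_k$, because the functions $\psi(u_k-\lambda_{j,k})$ are then bounded in $W^{1,2}(B)$. This completes $(i)$ and $(ii)$.

Finally, let $(w,K')$ be a competitor in the definition of global minimiser. By the separation condition, $\ell$ extends from the exterior of a large ball to a locally constant label $\ell'$ on $\R^n\setminus K'$. Then $J(w,\ell')\subset K'$, and \eqref{ub} gives $(iv)$.
\end{proof}

\begin{rem}\label{r:macro}
Without rescaling, $\Gamma$-convergence shows that along a subsequence of $\e\to0$ the functions $u$ converge to a minimiser $u_0$ of \eqref{MSprob}, with convergence of the energy measures. As in Steps 1 and 4, properties $(i)$--$(iii)$ hold with a single label and with $K_0:=\operatorname{supp}(\HH^{n-1}\llcorner S_{u_0})$. The same is true if $g$ depends on $\e$ and converges in $L^2$.
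\end{rem}

\begin{corollary}\label{c:pt}
The estimates \eqref{pt} hold whenever $\e\le r\le1$ and $B_r(x)\cap K=\emptyset$.
\end{corollary}

\begin{proof}
By Proposition \ref{p:blow} and a contradiction argument, there is $L$ such that for $L\e\le r\le1/L$ we have $\Theta(x,s)\le\tau_0$ for some $s\in[r/L,r]$. Then Lemma \ref{l:clear} applies. If $r>1/L$ we reduce $r$, and if $r<L\e$ we use \eqref{pt} at the scale $\e$.
\end{proof}

\section{Regularity of the diffuse crack}\label{s:reg}

\subsection{The excess}
Let $\zeta_*(t)=\sin t$ for $|t|\le\pi/2$ and $\zeta_*(t)=\sign t$ otherwise. Given a \emph{level} $\lambda\in\R$, $r>0$ and $\nu\in S^{n-1}$, we set
\[
\zeta=\zeta_r:=\zeta_*\Big(\frac{u-\lambda}{\sqrt r}\Big),\qquad S=S_r:=\Big(v-\frac{v^2}2\Big)\zeta,
\]
\[
\xi_\nu:=\se-(1-v)\zeta\,\partial_\nu v=\frac{|\e\nabla v-(1-v)\zeta\nu|^2}{2\e}+\frac{(1-v)^2(1-\zeta^2)}{2\e}+\bu .
\]
The \emph{excess} is $X(x,r,\nu):=r^{1-n}\int_{B_r(x)}\xi_\nu\,dx$, computed with $\zeta_r$. It is invariant under rescaling. We have
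\begin{equation}\label{dS}
|\nabla S-(1-v)\zeta\nabla v|\le\big((1-\zeta^2)\bu/r\big)^{1/2},\qquad\se\le2\xi_\nu+2(1-v)^2/\e .
\end{equation}
Replacing $\zeta_r$ by $\zeta_s$ with $s<r$ multiplies $\xi_\nu$ by at most $3$. Moreover $|\nu-\nu'|^2(1-v)^2/\e\le C(\xi_\nu+\xi_{\nu'})$ and $\xi_{\nu'}\le2\xi_\nu+2|\nu-\nu'|^2\se$. By \eqref{ahl} and \eqref{dS} we deduce that, for $x\in K$ and $\e\le r\le1$,
\begin{equation}\label{tilt}
\begin{split}
|\nu-\nu'|^2&\le C\big(X(x,r,\nu)+X(x,r,\nu')\big),\\
X(x,r,\nu')&\le2X(x,r,\nu)+C|\nu-\nu'|^2 .
\end{split}
\end{equation}

\begin{lemma}\label{l:H}
Consider a sequence of minimisers, points $x_k\in K$, radii with $\e_k\ll r_k\ll1$, and $\nu_k\to\nu$.

$(i)$ If $X(x_k,r_k,\nu_k)\to0$, every blow-up limit at $(x_k,r_k)$ has $K_\infty\cap B_1=\nu^\perp\cap B_1$. Moreover $\zeta\to\sign(x\cdot\nu)$ locally uniformly in $B_1\setminus\nu^\perp$.

$(ii)$ If $(r_k/\e_k)^{n-1}X(x_k,r_k,\nu_k)\to0$, then, along a subsequence and for some $b$, the rescalings at $(x_k,\e_k)$ satisfy $v\to q(|x\cdot\nu-b|)$ and $v\zeta\to\sign(x\cdot\nu-b)\,q(|x\cdot\nu-b|)$ locally uniformly in $\R^n$.
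\end{lemma}

\begin{proof}
$(i)$ By \eqref{dS}, $|\nabla S|\le\se+o(1)$ and $\partial_\nu S=\se+o(1)$ in $L^1(B_1)$. So the limit of $S$ satisfies $\partial_\nu S_\infty=|DS_\infty|=\HH^{n-1}\llcorner K_\infty$. It is therefore a monotone function of $x\cdot\nu$ which grows only by unit jumps. Since $|S_\infty|\le\frac12$ and $0\in K_\infty$, it equals $\frac12\sign(x\cdot\nu)$.

$(ii)$ By Lemma \ref{l:basic}, $v$ and $v\zeta$ converge locally uniformly to functions $v_\infty$ and $\psi$. In $L^2_{\rm loc}$ the quantities $\nabla v-(1-v)\zeta\nu$, $(1-v)(1-\zeta^2)$ and $v\nabla\zeta$ tend to zero. Hence $|\nabla v_\infty|\le1-v_\infty$, and $v_\infty<1$ everywhere because $v_\infty(0)\le\frac12$. It follows that $|\psi|=v_\infty$ and $\nabla\psi=(1-|\psi|)\nu$. Integrating this equation gives the claim.
\end{proof}

\subsection{Decay of the excess}
Set $\gamma:=1/(4n+4)$. In the next proposition the high power of $\e/r$ is what will allow us to reach the scale $\e$.

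\begin{prop}\label{p:decay}
There is $C_*=C_*(n)$ such that for every $\theta\in(0,\frac1{16}]$ there are $\tau,C>0$ with the following property. If $x\in K$ and $X(x,r,\nu)+r+\e/r\le\tau$, then, for the same level and some $\nu'$,
\[
X(x,\theta r,\nu')\le C_*\theta\,X(x,r,\nu)+C\big(r+(\e/r)^{1/\gamma}\big).
\]
\end{prop}

\begin{proof}
We take a sequence of counterexamples with $\tau\to0$ and $C\to+\infty$. We rescale so that $B_r(x)$ becomes $B_4$, rotate so that $\nu=e_n$, and drop the index. Writing $X$ for the excess and $\e$ for the rescaled parameter, we have $X\to0$ and $r+\e^{1/\gamma}=o(X)$. We work with $\zeta=\zeta_1$, and set $I=(-1,1)$ and
\[
\omega(x'):=\int_{-2}^2\xi_{e_n}(x',t)\,dt,\qquad\text{so that}\quad\int_{B_3'}\omega\le CX .
\]
By Lemma \ref{l:H}$(i)$ and Corollary \ref{c:pt} there is $\beta\to0$ such that, in $B_3'\times[-2,2]$,
\begin{equation}\label{far}
\begin{split}
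v\ge1-\beta\ \text{ and }\ \pm(u-\lambda)\ge3\quad&\text{for }\pm x_n\ge\beta,\\
\e|\nabla u|^2+1-v+\e|\nabla v|\le C\e X\quad&\text{for }|x_n|\ge\tfrac14 .
\end{split}
\end{equation}
We define the height of the crack as $\phi(x'):=-\int_IS(x',t)\,dt$. By \eqref{dS} we have $\int_I\se\,dt\le C(1+\omega)$, and hence $|\nabla\phi|\le C(\sqrt\omega+\omega)$.

\smallskip
{\bf Step 1:} good lines. Let $\kappa=\kappa(n)$ be small. Let $G$ be the set of $x'\in B_1'$ at which $\omega$ and its maximal function are at most $\kappa$; we discard null sets when needed. Then $|B_1'\setminus G|\le CX$.

Let $x'\in G$. By \eqref{far} the vertical segment over $x'$ meets $K$. Let $t^-\le t^+$ be the extreme heights at which it does, and $y=(x',t^+)$. Since $\int v^2|\partial_nu|^2dt\le\kappa$, we have $\zeta=1$ above $t^+$ and $\zeta=-1$ below $t^-$. Moreover $X(y,s,e_n)\le C\kappa$ for all $s\le1$. So, for small $\kappa$, Lemma \ref{l:H}$(i)$ and \eqref{far} give a constant $L=L(n)$ such that
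\begin{equation}\label{cone}
|z_n-t^+|\le|z'-x'|+L\e\qquad\text{for all }z\in K\cap(B_1'\times[-2,2]).
\end{equation}
In particular $t^+-t^-\le L\e$. Decreasing $\kappa$, we get $v\le3/4$ on $[t^-,t^+]$ from Lemma \ref{l:H}$(ii)$. Therefore
\begin{equation}\label{mid}
\int_I(1-\zeta^2)\,dt\le C\e\omega .
\end{equation}
On this line $\psi:=v\zeta$ thus solves $\e\psi'=1-|\psi|+f$ with $\int_If^2\le C\e\omega$. Let $t_0$ be a zero of $\psi$ and $\psi_0(t):=\sign(t-t_0)\,q(|t-t_0|/\e)$. For $|t-t_0|\le\e$ we use Gronwall's lemma. For $\pm(t-t_0)\ge\e$ the function $\psi$ keeps the sign of $\psi_0$, since $\e(\psi-\psi_0)'=\mp(\psi-\psi_0)+f$ as long as it does. We obtain
\[
\sup_I|\psi-\psi_0|^2+\frac1\e\int_I|\psi-\psi_0|^2dt\le C\omega .
\]
Put $\bar\omega:=\omega+X$. Together with \eqref{mid}, and since $e^{-c/\e}=o(\e X)$, this yields
\begin{equation}\label{prof}
|\phi-t_0|\le C\e\sqrt{\bar\omega},\qquad\int_I\big|v-q(|t-\phi|/\e)\big|^2dt\le C\e\bar\omega .
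\end{equation}

On the remaining lines $\int_I(1-\zeta^2)\,dt\le2\beta$. Hence $\int_{B_1'\times I}(1-\zeta^2)=o(X)$, and \eqref{dS} and \eqref{far} give
\begin{equation}\label{null}
\int_I\xi_\nu\,dt=\int_I\se\,dt-\nu\cdot(-\nabla\phi,1)+o(X)\quad\text{in }L^1(B_1'),\text{ uniformly in }\nu .
\end{equation}

\smallskip
{\bf Step 2:} a model configuration. The maximal function of $|\nabla\phi|$ is bounded on $G$. So $\phi|_G$ has a $C$-Lipschitz extension $\tilde\phi$ with $\|\tilde\phi\|_\infty\to0$, and
\[
\int_{B_1'}\big(|\nabla\tilde\phi|^2+|\nabla\tilde\phi-\nabla\phi|\big)\le CX .
\]
By \eqref{cone}, the part of $K$ in $B_1'\times[-2,2]$ lies in $\{|x_n-\tilde\phi|<h\}$, where $h:=C(\e+\dist(x',G))$ tends to zero uniformly. Let $\bar u^+$ be equal to $u$ above the graph of $\tilde\phi+h$, and extend it below by vertical reflection across this graph. Define $\bar u^-$ symmetrically. Then $\int_{B_1'\times I}|\nabla\bar u^\pm|^2\le CX$.

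Given $f\colon B_1'\to[-\frac18,\frac18]$ and functions $z^\pm$, we define a pair $V[f,z^\pm]$ as follows. Its first component is $z^\pm$ on $\{\pm(x_n-f)>0\}$. Its second component is $q(|x_n-f|/\e)$ for $|x_n|\le\frac12$, is $v$ for $|x_n|\ge\frac34$, and is interpolated linearly in between. By \eqref{far}, its energy on a vertical segment is at most
\begin{equation}\label{model}
1+\Big(\frac12+o(1)\Big)|\nabla f|^2+\int_f^1|\nabla z^+|^2dt+\int_{-1}^f|\nabla z^-|^2dt+o(X).
\end{equation}
We claim that $V_0:=V[\tilde\phi,\bar u^\pm]$ satisfies
\begin{equation}\label{close}
\int_{B_1'\times I}\Delta(U,V_0)\,dx=o(X).
\end{equation}
By \eqref{far} every line contributes $o(1)$, which is enough outside $G$. We show that a line over $G$ contributes at most $C\e\bar\omega$. For the first term of $\Delta$ this is \eqref{prof}. The second term vanishes for $|t-\phi|\ge h=C\e$. Where $|t-t_0|\le C\e\sqrt{\bar\omega}$ it is at most $C\sqrt{\bar\omega}$, because so is the phase field of $V_0$. On the interval $J=(t_0+C\e\sqrt{\bar\omega},\phi+h)$ we have $v\ge|\psi|\ge c(t-t_0)/\e$. Since $u=\bar u^+$ at the upper end of $J$, Hardy's inequality gives
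\[
\int_J\vartheta^2dt\le\frac2\e\int_J|u-\bar u^+|^2dt\le\frac8\e\int_J(t-t_0)^2|\partial_n(u-\bar u^+)|^2dt\le C\e\omega .
\]
The interval below $t_0$ is treated in the same way, and \eqref{close} follows.

\smallskip
{\bf Step 3:} harmonic approximation. After subtracting their means, $\tilde\phi/\sqrt X$ and $\bar u^\pm/\sqrt X$ converge weakly in $W^{1,2}$, along a subsequence, to functions $f$ and $z^\pm$. Let $\mathfrak m$ be the weak limit of $X^{-1}\int_I\xi_{e_n}dt$ on $B_1'$, and set
\[
\mathcal D(f,z):=\frac12|\nabla f|^2+\int_0^1|\nabla z^+|^2dt+\int_{-1}^0|\nabla z^-|^2dt .
\]
For $p\in\R^{n-1}$ let $\nu_p$ be the unit vector in the direction of $(-\sqrt Xp,1)$. By \eqref{null},
\begin{equation}\label{tilted}
\frac1X\int_I\xi_{\nu_p}dt\ \rightharpoonup\ \mathfrak m+\Big(\frac12|p|^2-p\cdot\nabla f\Big)dx' .
\end{equation}
Since $\xi_{\nu_p}\ge\bu$ and $p$ is arbitrary, we get $\mathfrak m\ge\mathcal D(f,z)\,dx'$.

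Let $s<1$ be such that $\partial B_s'$ is not charged by the limit of $X^{-1}(\omega+|\nabla\tilde\phi|^2+\int_I|\nabla\bar u^\pm|^2dt)$. Let $\hat f,\hat z^\pm$ agree with $f,z^\pm$ outside compact subsets of $B_s'$ and $B_s'\times I$. We multiply them by $\sqrt X$, restore the means, and join them to $\tilde\phi,\bar u^\pm$ by cut-off functions, truncating the height at $\pm\frac18$. By the strong $L^2$-convergence, \eqref{far} and \eqref{model}, this gives a pair $V_1$, equal to $V_0$ outside a compact subset of $B_s'\times I$, with
\[
AT_\e(V_1,B_s'\times I)\le|B_s'|+X\int_{B_s'}\mathcal D(\hat f,\hat z)+o(X).
\]
By \eqref{close} there are $s'\downarrow s$ such that $\Lambda:=\{s'<|x'|<s'+\e\}$ satisfies $\int_{\Lambda\times I}\Delta(U,V_0)=o(\e X)$. In $\Lambda\times I$ we pass from $V_0$ to $U$ along geodesics, with parameter $(|x'|-s')/\e$. This parameter does not depend on $x_n$. So by \eqref{conv} the vertical derivative and the potential contribute at most a convex combination of the line energies of $V_0$ and $U$, plus $\e^{-1}\int\Delta$. By \eqref{null} and \eqref{model} this is $|\Lambda|+o(X)$. The horizontal derivatives contribute $o(X)$, since $\frac\e2|\partial_kU|^2\le\xi_{e_n}$ for $k<n$.

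The resulting pair has the trace of $U$ on the boundary of $B'_{s'+\e}\times I$. By \eqref{am} and \eqref{null} we get $\mathfrak m(B_s')\le\int_{B_s'}\mathcal D(\hat f,\hat z)$. Hence $\mathfrak m=\mathcal D(f,z)\,dx'$, $f$ is harmonic, and $z^\pm$ are harmonic in the half-cylinders with Neumann condition on $\{x_n=0\}$.

\smallskip
{\bf Step 4:} conclusion. Take $p=\nabla f(0)$, integrate \eqref{tilted} over $B'_{4\theta}$, and subtract the integral of $\bu/X$ over $(B'_{4\theta}\times I)\setminus B_{4\theta}$. We find
\[
\limsup\frac1X\int_{B_{4\theta}}\xi_{\nu_p}\le\frac12\int_{B'_{4\theta}}|\nabla f-p|^2+\sum_\pm\int_{B_{4\theta}\cap\{\pm x_n>0\}}|\nabla z^\pm|^2\le C(n)\theta^n .
\]
Passing from $\zeta_1$ to $\zeta_{4\theta}$ costs a factor $3$. For large $C_*(n)$ this is a contradiction.
\end{proof}

\begin{definition}
Let $R\le1$. A point $x\in K$ is \emph{$R$-regular} if there is a level $\lambda$ such that every $y\in K\cap B_R(x)$ has a unit vector $\nu_y$ with
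\[
X(y,r,\nu_y)\le(r/R)^{3/4}\qquad\text{for all }r\in[\e,R].
\]
We denote by $\Sigma_R$ the set of points of $K$ which are not $R$-regular.
\end{definition}

The sets $\Sigma_R$ increase with $R$. If $x$ is $R$-regular, all points of $K\cap B_{R/2}(x)$ are $R/2$-regular.

\begin{theorem}[Uniform regularity]\label{t:reg}
There are $\tau,c>0$, depending only on $n$, such that every $x\in K$ with $X(x,R,\nu)+R+\e/R\le\tau$ is $cR$-regular.
\end{theorem}

\begin{proof}
Choose $\theta$ with $C_*\theta\le\frac12\theta^{1-\gamma}$, and let $r_*:=R(\e/R)^{1-\gamma}$. For $r_*\le r\le R$ we have $r+(\e/r)^{1/\gamma}\le2\tau^\gamma r/R$. So for small $\tau$ we can iterate Proposition \ref{p:decay} at any $y\in K\cap B_{R/2}(x)$, and we get
\[
\min_\nu X(y,r,\nu)\le C\tau^\gamma(r/R)^{1-\gamma}\qquad\text{for }r_*\le r\le R/2 .
\]
For $\e\le r\le r_*$ we simply enlarge the ball:
\[
\min_\nu X(y,r,\nu)\le C(r_*/\e)^{n-1}(r_*/R)^{1-\gamma}\le C(\e/R)^{1-(n+1)\gamma}\le C(r/R)^{3/4}.
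\]
Let $\nu_y$ be the best direction at the scale $\e$. Summing the changes of direction over dyadic scales by \eqref{tilt}, we get $X(y,r,\nu_y)\le C(r/R)^{3/4}$.
\end{proof}

\begin{corollary}\label{c:reg}
Let $x$ be $R$-regular, with $\e\le R$, and let $y,y'\in K\cap B_{R/4}(x)$.

$(a)$ We have $|\nu_y-\nu_{y'}|\le C((|y-y'|+\e)/R)^{3/8}$.

$(b)$ As $\e/r+r/R\to0$, the set $K\cap B_r(y)$ is at Hausdorff distance $o(r)$ from $(y+\nu_y^\perp)\cap B_r(y)$. Outside an $o(r)$-neighbourhood of this disc, $\pm(u-\lambda)\ge\sqrt r$ on its two sides in $B_r(y)$.

$(c)$ As $\e/R\to0$, there is a hyperplane $H_y\perp\nu_y$ such that $v=q(\dist(\cdot,H_y)/\e)+o(1)$ in $B_{T\e}(y)$, for each fixed $T$. Outside an $o(\e)$-neighbourhood of $H_y$, $\zeta_{4\e}=\pm1$ on its two sides in this ball.

$(d)$ In $B_{R/4}(x)\cap\{d\ge\e\}$ we have
\[
|\nabla u|^2\le CR^{-3/4}d^{-1/4},\qquad1-v+\e|\nabla v|\le C\big(e^{-cd/\e}+\e R^{-3/4}d^{-1/4}\big).
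\]

$(e)$ Let $\sigma\in(0,\frac12]$. If $\e/R$ is small, depending on $\sigma$, then in $B_{cR}(x)$ we have $|\zeta_{4\e}|=1$ on $\{v>\sigma\}$, and $|\nabla S_{4\e}|\le\su+\bu\,1_{\{v\le\sigma\}}$.
\end{corollary}

\begin{proof}
Property $(a)$ follows from \eqref{tilt}, $(b)$ and $(c)$ from Lemma \ref{l:H}, and $(d)$ from Corollary \ref{c:pt}. The first part of $(e)$ follows from $(b)$ where $d\ge T\e$ with $T$ large, and from $(c)$ elsewhere. For the second part, \eqref{dS} and Young's inequality give
\[
|\nabla S_{4\e}|\le\frac\e2|\nabla v|^2+\frac{(1-v)^2\zeta^2}{2\e}+\frac{1-\zeta^2}{16\e}+\bu\,1_{\{|\zeta|<1\}},
\]
and $(1-v)^2\ge\frac14$ where $|\zeta|<1$.
\end{proof}

\begin{rem}\label{r:limit}
In the setting of Remark \ref{r:macro}, let $x\in K_0$ be a limit of $R$-regular points, with $R$ fixed. Passing to the limit in $(a)$ and $(b)$, we see that in $B_{cR}(x)$ the set $K_0$ is a $C^1$ graph whose normal satisfies $|\nu(y)-\nu(y')|\le C(|y-y'|/R)^{3/8}$. The graph has no holes, because $u$ can cross the level $\lambda$ only in $K$. Moreover $\int_{B_r(x)}|\nabla u_0|^2=o(r^{n-1})$.
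\end{rem}

\subsection{Size of the irregular set}
In the setting of Proposition \ref{p:blow} or Remark \ref{r:macro}, let $\mu$ be the limit of the energy measures. We call a point $y$ \emph{flat} if, along some sequence $s\to0$, the measures $s^{1-n}\mu(y+s\,\cdot)$ converge to $\HH^{n-1}$ on a hyperplane. By rectifiability, $\HH^{n-1}$-a.e.\ point of $K_\infty$ is flat.

\begin{lemma}\label{l:F}
Let $y$ be flat, $y_k\in K_k$, $y_k\to y$ and $s_k\to0$. Then infinitely many $y_k$ are $s_k$-regular, in the rescaled variables.
\end{lemma}

\begin{proof}
By a diagonal argument there are $s_k'\to0$, with $s_k'\gg s_k+\e_k$, such that a blow-up limit at $(y_k,s_k')$ has energy measure $\HH^{n-1}\llcorner\nu^\perp$. By Proposition \ref{p:blow}$(iii)$, the pair $(u_\infty,\ell)$ takes two different constant values on the two half-spaces. We take as level the mean of the values of $u_k$ at $\pm\nu$. For a small fixed $s$ we then have $S_s\to\frac12\sign(x\cdot\nu)$, up to reversing $\nu$. By \eqref{dS}, $\int_{B_s}\xi_\nu=\int_{B_s}(\se-\partial_\nu S_s)+o(1)\to0$. So Theorem \ref{t:reg} applies.
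\end{proof}

\begin{prop}\label{p:por}
There is $\beta=\beta(n)>0$ such that, for $\e\le R\le1$, the set $\Sigma_R$ can be covered by $CR^{1-n+\beta}$ balls of radius $R$.
\end{prop}

\begin{proof}
There is $L=L(n)\ge4$ such that, for $x\in K$ and $4L\e\le r\le1/L$, the ball $B_{r/4}(x)$ contains an $r/L$-regular point. Otherwise we blow up a sequence of counterexamples. The limit has a flat point in $B_{1/8}$ by Proposition \ref{p:blow}, which contradicts Lemma \ref{l:F}.

Let $A_r$ be the $r$-neighbourhood of $\Sigma_r$, and let $x_1,\dots,x_J$ be a maximal $r$-separated subset of $\Sigma_r$. Choose $r/L$-regular points $y_i\in B_{r/4}(x_i)$. The balls $B_{r/4L}(y_i)$ are disjoint and lie in $A_r\setminus A_{r/4L}$. By \eqref{ahl},
\[
AT_\e(U,A_r)-AT_\e(U,A_{r/4L})\ge cJr^{n-1}\ge c\,AT_\e(U,A_r).
\]
Iterating, we get $AT_\e(U,A_r)\le Cr^\beta$, and hence $J\le Cr^{1-n+\beta}$.
\end{proof}

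\section{Proof of the error estimate in dimension $n\ge2$}\label{s:n}

Theorem \ref{t:A} follows from Proposition \ref{p:red} and the two propositions below.

\subsection{Lower-bound inequality}
\begin{prop}\label{p:lown}
We have $m\le\tilde m_\e+C\e^\alpha$.
\end{prop}

\begin{proof}
Let $R=\e^{1/2}$ and $h=\e^{3/4}$. We divide $\Omega$ into congruent boxes $Q$ with sides comparable to $cR$, with $c$ small. By \eqref{ahl} we can translate the grid so that its faces meet $\{d<h\}$ in a set of area at most $Ch/R$. We call $Q$ \emph{bad} if $\dist(Q,\Sigma_R)\le R$, and we set $w=0$ on bad boxes. By Proposition \ref{p:por} their total perimeter and volume are at most $CR^\beta$. On the other boxes which miss $\{d<10h\}$ we set $w=u$.

Let $\{y_i\}$ be a maximal $h$-separated subset of $K$. Choose $0\le\varphi_i\in C^\infty_c(B_{4h}(y_i))$ with $|\nabla\varphi_i|\le C/h$, $\sum\varphi_i\le1$, and $\sum\varphi_i=1$ on $\{d\le2h\}$. To each $R$-regular $y_i$ we attach the two numbers $u(y_i\pm5h\nu_{y_i})$.

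Let $Q$ be one of the remaining boxes. We apply Corollary \ref{c:reg} at a nearby point of $K$, with $S=S_{4\e}$. By $(d)$ and $(e)$ we have $|S|\ge\frac12-\sqrt\e$ on $Q\cap\{d\ge h\}$. By the coarea formula and $(e)$, there is $t$ with $|t|<\frac12-\sqrt\e$ such that the perimeter of $\{S>t\}$ in $Q$ is at most
\[
(1+C\sqrt\e)\,AT_\e(U,Q\cap\{d<h\}).
\]
If $B_{4h}(y_i)$ meets $Q$, then by $(b)$ the two numbers attached to $y_i$ lie on opposite sides of the level used in $Q$. We call them $u_i^+>u_i^-$ and set
\[
w:=\Big(1-\sum_i\varphi_i\Big)u+\sum_i\varphi_iu_i^\pm\qquad\text{on }Q\cap\{\pm(S-t)>0\}.
\]
At a point of $B_{4h}(y_i)\cap\{d\ge h\}$ this formula selects the number attached to the side of $y_i+\nu_{y_i}^\perp$ on which the point lies. This choice does not depend on $Q$. So between two boxes which are not bad, $w$ can jump only in $\{d<h\}$.

By $(b)$ and $(d)$ we have $|\nabla w|^2\le CR^{-3/4}h^{-1/4}$ in $\{d<4h\}$, a set of volume at most $Ch$. On $\{d\ge4h\}$ we have $w=u$ outside the bad boxes, and $1-v\le C\e/h$ by Corollary \ref{c:pt}. Summing up,
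\[
m\le M\!S(w)+\F(w)\le\tilde m_\e+C\big(R^\beta+(h/R)^{3/4}+\e/h\big).\qedhere
\]
\end{proof}

\subsection{Upper-bound inequality}
For a compact null set $K_0$ let $V(t)$ be the volume of its $t$-neighbourhood, and let $v_0:=q(\dist(\cdot,K_0)/\e)$. Then
\begin{equation}\label{tube}
\int_\Omega\su(v_0)\,dx=\frac2{\e^2}\int_0^{+\infty}e^{-2t/\e}V(t)\,dt .
\end{equation}

\begin{prop}
For $u_0,K_0$ as in Remark \ref{r:macro} we have $AT_\e(u_0,v_0)+\F(u_0)\le m+C\e^\alpha$.
\end{prop}

\begin{proof}
By \eqref{tube} it suffices to show that $V(t)\le2t\HH^{n-1}(K_0)+Ct^{1+\alpha}$ for small $t$. Let $R=t^{1/2}$, $s=t^{3/4}$, and let $A$ be the $t$-neighbourhood of $K_0$. Then
\[
V(t)=|B_s|^{-1}\int_\Omega|A\cap B_s(y)|\,dy .
\]
We pass to the limit in \eqref{ahl} and in Proposition \ref{p:por}. Outside $CR^{1-n+\beta}$ balls of radius $2R$, every point of $K_0$ is a limit of $R$-regular points. The points $y$ within distance $R$ of these balls contribute at most $CtR^\beta$. For any other $y$ with $A\cap B_s(y)\neq\emptyset$, the set $K_0\cap B_{2s}(y)$ is a graph with slope at most $C(s/R)^{3/8}$, by Remark \ref{r:limit}. Hence
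\[
|A\cap B_s(y)|\le2t\big(1+C(s/R)^{3/8}\big)\HH^{n-1}(K_0\cap B_{s+2t}(y)).
\]
Integrating in $y$ gives the claim.
\end{proof}

\section{Proof of the asymptotic expansion for $n=2$}\label{s:2}

\subsection{Structure of the crack}
We use the following classification. A \emph{triod} is a union of three half-lines meeting at equal angles.

\begin{theorem}[\cite{DL,Dea}]\label{t:class}
Let $(u,K)$ be a global minimiser in $\R^2$ with $K=\operatorname{supp}(\HH^1\llcorner K)\ne\emptyset$. Then either $K$ is a line or a triod and $\nabla u=0$, or $K$ is a half-line and $u$ is given by \eqref{tip}, up to a rigid motion, a sign and an additive constant.
\end{theorem}

The case in which $\R^2\setminus K$ is disconnected is due to David and L\'eger \cite{DL}. In the other case the separation condition is void, so that $(u,K)$ is an absolute minimiser, and the result is proved in \cite[Section 3]{Dea}. It is phrased there in the language of \cite{DLF}; the proof uses absolute minimality and earlier results on global minimisers \cite{Bon,BD,DL}.

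Let $u_0,K_0$ be as in Remark \ref{r:macro}. By a diagonal argument, every blow-up limit of $u_0$, even with moving centres, is a limit as in Proposition \ref{p:blow}, and so is described by Theorem \ref{t:class}. By Lemma \ref{l:F} and Remark \ref{r:limit}, a point of $K_0$ is flat if and only if it is a limit point of $R$-regular points for some $R>0$.

Let $p\in K_0$ be non-flat. Then all blow-ups at $p$ are half-lines or triods with vertex $0$, and their other points are flat. Arguing by contradiction with Lemma \ref{l:F}, we find $c>0$ such that Remark \ref{r:limit} applies with $R=c|x-p|$ at all $x\in K_0\setminus\{p\}$ near $p$. So near $p$ the set $K_0$ consists of one or three almost radial arcs, and $p$ is a crack tip or a triple junction. In particular there are finitely many non-flat points $p_1,\dots,p_J$, and $K_0$ is a finite union of rectifiable arcs.

The diffuse crack has the same structure down to the scale $\e$.

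\begin{lemma}\label{l:struct}
Along the sequence of Remark \ref{r:macro} there are points $p_j^\e\to p_j$ and a constant $c_0>0$ with the following properties.

$(i)$ If $\e\ll r_\e\ll1$, every blow-up limit of $U$ at $(p_j^\e,r_\e)$ is a half-line or a triod with vertex $0$, according to the type of $p_j$.

$(ii)$ Let $\rho(x):=\min\{1,\min_j|x-p_j^\e|\}$. For small $\e$, every $x\in K$ with $c_0\rho(x)\ge\e$ is $c_0\rho(x)$-regular.
\end{lemma}

\begin{proof}
Fix $j$. We call $B_r(x)$ \emph{centred} if, in this ball, $K$ is within Hausdorff distance $\beta_0r$ of a cone of the type of $p_j$ with vertex $x$. We take $\beta_0$ so small that any line, half-line or triod which is that close to such a cone has the same type, and has its vertex in $B_{r/10}(x)$.

By Proposition \ref{p:blow}, Theorem \ref{t:class} and a contradiction argument, there is $L$ with the following property. If $B_r(x)$ is centred and $L\e\le r\le1/L$, then $B_{r/2}(x')$ is centred for some $x'\in B_{r/5}(x)$. For a small fixed $r_0$ and small $\e$, the ball $B_{r_0}(p_j)$ is centred. We iterate down to the scale $L\e$ and call $p_j^\e$ the last centre.

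At each scale $r=2^{-k}r_0\ge L\e$ there is then a centred ball with centre in $B_{2r/5}(p^\e_j)$. This gives $(i)$. It also shows that limit points of $p_j^\e$ are not flat, so that $p_j^\e\to p_j$.

If $(ii)$ fails, there are $x_k\in K$ with $\rho(x_k)\ge k\e_k$ which are not $\rho(x_k)/k$-regular. If $\rho(x_k)\to0$ we blow up at the nearest $p_j^\e$, at the scale $\rho(x_k)$; otherwise we do not rescale. In both cases $x_k$ subconverges to a flat point, which contradicts Lemma \ref{l:F}.
\end{proof}

\subsection{Lower-bound inequality}
\begin{prop}\label{p:low2}
Along the sequence of Remark \ref{r:macro}, if $u_0$ has $N_0$ crack tips, then
\[
m\le\tilde m_\e+\Big(\frac{5N_0}{2\pi}+o(1)\Big)\e|\log\e| .
\]
If $g$ depends on $\e$, both minimum values refer to the datum $g_\e$.
\end{prop}

\begin{proof}
We fix a small $\sigma>0$, then a small $\kappa\le\sigma$, and then a large $L\ge1/\kappa$. The constants $C$ may depend on the sequence but not on $\sigma,\kappa,L$, while $C_\sigma$ may depend on all of them. We set
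\[
\Omega_t:=\{\rho>t\},\qquad\mathcal N:=\{d\le5\kappa\rho\},\qquad\omega:=\rho^{-3/4}\min\{d+\e,\rho\}^{-1/4}.
\]
By Lemma \ref{l:struct} and Corollaries \ref{c:pt} and \ref{c:reg}, in $\Omega_{L\e/2}$ we have
\begin{equation}\label{pt2}
|\nabla u|^2\le C\omega,\qquad1-v+\e|\nabla v|\le C(e^{-cd/\e}+\e\omega)\qquad\text{where }d\ge\e .
\end{equation}
We shall repeatedly use the following elementary fact.

\smallskip
$(*)$ Let $A>1$. If the numbers $f_\e(r)$ are uniformly bounded, and $\limsup f_\e(r_\e)\le f_0$ whenever $\e\ll r_\e\ll1$, then their sum over $r=A^{-k}\in[\e,1]$ is at most $(f_0/\log A+o(1))|\log\e|$.

\smallskip
{\bf Step 1:} construction of a sharp crack. By a \emph{chart} we mean a ball $B_{100\kappa\rho(x)}(x)$ with $x\in K\cap\Omega_{L\e}$, in coordinates such that $\nu_x=e_2$. By Corollary \ref{c:reg}, for suitable $\kappa$ and $L$, all points $y,y'\in K$ in a chart satisfy
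\[
|\nu_y-e_2|\le\sigma,\qquad|y_2-y_2'|\le\sigma|y_1-y_1'|+3\e .
\]
Moreover property $(e)$ holds, and every vertical line in the middle half of the chart meets $K$.

Take a maximal family of points $x_i\in K\cap\Omega_{L\e}$ with $|x_i-x_j|\ge\kappa\min\{\rho(x_i),\rho(x_j)\}$. We move each of them, by at most $\e$, onto the line $H_{x_i}$. Each dyadic range of $\rho$ contains at most $C_\sigma$ of these points. In a chart they are ordered by their first coordinate, and consecutive points are at a distance between $\kappa\rho/2$ and $3\kappa\rho$.

For each consecutive pair let $Q\subset\mathcal N$ be the square which has the chord between the two points as a median. In coordinates $(s,t)$ along and across the chord, and with $S=S_{4\e}$, we set $\phi(s):=-\int S(s,t)\,dt$, the integral being taken in $Q$.

Let $\iota$ denote quantities which tend to zero with $\e/\rho$, for fixed $\sigma$ and $\kappa$. Off $K$ we have $\frac12-|S|=\frac12(1-v)^2$. By \eqref{pt2}, on a line $\{s=\text{const}\}$ the integral of this quantity over $\{d\ge T\e\}$ is at most $C\e(e^{-cT}+\e/\rho)$. By Corollary \ref{c:reg}$(c)$ and the oddness of the limit profile, the graph of $\phi$ is therefore within $\iota\e$ of $H_y$ in $B_{10\e}(y)$, for each $y\in K\cap Q$. Moreover $\int\nabla S\,dt=(-\phi',1+\iota\e/\rho)$. So the graph has length at most $\int_Q|\nabla S|+\iota\e$.

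We inscribe in the graph a polygon with horizontal steps between $\e$ and $2\e$, and move its ends to the ends of the chord. Let $\Gamma$ be the union of these polygons and $D:=\dist(\cdot,\Gamma)$. For large $L$, the set $\Gamma$ is a $2\sigma$-Lipschitz graph in each chart which meets $\Omega_{2L\e}$, and
\begin{equation}\label{vD}
|D-d|\le C\e,\qquad|v-q(D/\e)|<\sigma\qquad\text{in }\mathcal N\cap\Omega_{2L\e}.
\end{equation}

Only consecutive squares overlap. They do so in a wedge transversal to $K$ with apex $x_i$, whose opening is the angle $\theta_i$ between the two chords. The integral of $\su+\bu1_{\{v\le\sigma\}}$ over this wedge is at most $C(\theta_i+\iota)\e$. In $B_{C\e}(x_i)$ this follows from $\se\le2\xi_\nu+2/\e$ and regularity, and elsewhere from \eqref{pt2}. By Lemma \ref{l:struct}$(i)$, $\theta_i\to0$ when $\e\ll\rho(x_i)\ll1$. Hence Corollary \ref{c:reg}$(e)$ and $(*)$ give
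\begin{equation}\label{len}
\HH^1(\Gamma)\le\int_{\mathcal N}\big(\su+\bu1_{\{v\le\sigma\}}\big)dx+o(\e|\log\e|).
\end{equation}

\smallskip
{\bf Step 2:} replacing $v^2$ by a function of $D$. By \eqref{pt2} and \eqref{vD} there is $C_1$ such that $1-v\le C_1e^{-cD/\e}+C\e\omega$ in $\mathcal N\cap\Omega_{2L\e}$. Set
\[
F(t):=\big(q(t)-\min\{2\sigma,C_1e^{-ct}\}\big)_+^2 .
\]
This is a distribution function with an exponential tail, and it vanishes where $q\le2\sigma$. Its mean satisfies
\[
\bar t_\sigma:=\int_0^{+\infty}(1-F)\,dt\ \longrightarrow\ \int_0^{+\infty}(1-q^2)\,dt=\frac32\qquad\text{as }\sigma\to0 .
\]
In $\Omega_{2L\e}$ we have
\[
F(D/\e)|\nabla u|^2\le\begin{cases}\bu1_{\{v>\sigma\}}+C\e\omega^2&\text{in }\mathcal N,\\ \se+2\e|\nabla u|^4&\text{outside }\mathcal N.\end{cases}
\]
The first line follows from \eqref{vD} where the minimum in $F$ equals $2\sigma$, and from \eqref{pt2} elsewhere. The second follows from $(1-v^2)|\nabla u|^2\le\frac{(1-v)^2}{2\e}+2\e|\nabla u|^4$.

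By \eqref{ahl}, the integral of $\omega^2$ over the part of $\mathcal N$ in a dyadic range of $\rho$ is at most $C\sqrt\kappa$. The integral of $|\nabla u|^4$ over $\{r<|x-p_j^\e|<2r\}\setminus\mathcal N$ is bounded. For $\e\ll r\ll1$, by Lemma \ref{l:struct}$(i)$, it tends to zero at a triple junction. At a tip its upper limit is at most $\frac{\log2}{2\pi}$, because \eqref{tip} has $|\nabla u|^2=1/(2\pi r)$. By $(*)$ and \eqref{len},
\begin{equation}\label{stepB}
\HH^1(\Gamma)+\int_{\Omega_{2L\e}}F(D/\e)|\nabla u|^2dx\le AT_\e(u,v)+\Big(\frac{N_0}\pi+C\sqrt\sigma+o(1)\Big)\e|\log\e| .
\end{equation}

\smallskip
{\bf Step 3:} closing a gap of half-width $h$. By a partition of unity we construct a smooth field $Y$ on $\Omega_{2L\e}\setminus\Gamma$ with $|Y|\le1$ and $|\nabla^kY|\le C_\sigma\rho^{-k}$ for $k=1,2$. We require that, in each chart, $|Y\mp e_2|\le C\sigma$ at the points above, respectively below, $\Gamma$ with $D\le\kappa\rho$.

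Let $h>0$ satisfy $q(h/\e)\ge2\sigma$, so that $\e\le C_\sigma h$. Let $h':=(1+C\sigma)h$ and $\Lambda:=C_\sigma$, with large constants. We define
\[
\Psi(x):=x+h'Y(x),\qquad w_h:=\begin{cases}u\circ\Psi&\text{in }\Omega_{\Lambda h}\setminus\Gamma,\\0&\text{elsewhere.}\end{cases}
\]
On $\Omega_{\Lambda h}\setminus\Gamma$ we have $|\nabla\Psi-\mathrm{Id}|\le C_\sigma h/\rho\ll1$, and $\Psi$ moves each side of $\Gamma$ away from $\Gamma$. So $\Psi$ is injective, and its image $A_h$ lies in $\{D\ge h\}\cap\Omega_{2L\e}$, where $v>\sigma$. The function $w_h$ jumps only on $\Gamma\cup\partial\Omega_{\Lambda h}$. Let $\mathbb T:=2\nabla u\otimes\nabla u-|\nabla u|^2\mathrm{Id}$. A change of variables gives
\[
\int_\Omega|\nabla w_h|^2dx\le\int_{A_h}\Big(|\nabla u|^2+h'\,\mathbb T:\nabla Y+C_\sigma\frac{h^2}{\rho^2}\bu\Big)dx .
\]
The last term contributes at most $C_\sigma h$, since $\int_{\{r<\rho\le2r\}}\bu\le Cr$.

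We compare the middle term with
\[
\mathcal T_\e:=\int_{\{d\ge\e\}\cap\Omega_{2L\e}}\mathbb T:\nabla Y\,dx .
\]
The two domains of integration differ only in $\{d\le C_\sigma h\}\cup\{\rho\le2\Lambda h\}$. By regularity and \eqref{ahl}, the integral of $\bu$ over $\{d\le C_\sigma h,\ r<\rho\le2r\}$ is at most $C_\sigma r(h/r)^{3/4}$ for $r\ge\Lambda h$. Summing over dyadic $r$, we see that the two integrals differ by at most $C_\sigma\log(2+h/\e)$.

Finally, \eqref{pt2} and \eqref{ahl} give $\|w_h-u\|_{L^1}\le C_\sigma h$ and $\int_\Omega(1-v)\le C_\sigma\e$. Altogether,
\begin{equation}\label{stepC}
\begin{split}
m\le M\!S(w_h)+\F(w_h)\le{}&\HH^1(\Gamma)+\int_{\{D\ge h\}\cap\Omega_{2L\e}}|\nabla u|^2dx+\int_\Omega av^2|u-g|^2dx\\
&+h'(\mathcal T_\e)_++C_\sigma h\log(2+h/\e).
\end{split}
\end{equation}
This is also true for $\Lambda h\ge1$, when $w_h=0$.

\smallskip
{\bf Step 4:} we have $\mathcal T_\e\le(N_0/\pi+o(1))|\log\e|$.

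Fix $A>1$. The contribution of an annulus $\{r<|x-p_j^\e|<Ar\}$ to $\mathcal T_\e$ is bounded and invariant under rescaling. Let $\e\ll r\ll1$. Along a subsequence the rescaled fields converge to a field $Y_\infty$ with $|Y_\infty|\le1$, Lipschitz on each side of $K_\infty$, and their gradients converge boundedly a.e. By Proposition \ref{p:blow}$(i)$ and $(ii)$, the contribution tends to $\int_{B_A\setminus B_1}\mathbb T_\infty:\nabla Y_\infty$.

At a triple junction this integral vanishes. At a tip, $\mathbb T_\infty$ is divergence-free off the half-line, and $|\mathbb T_\infty\nu|=1/(2\pi|x|)$ for every unit vector $\nu$. We integrate by parts. Each side of the half-line contributes at most $\frac1{2\pi}\log A$, and each circle at most $1$. The claim follows from $(*)$ by letting $A\to+\infty$.

\smallskip
{\bf Step 5:} conclusion. We integrate \eqref{stepC} with respect to the probability measure $dF(h/\e)$. The mean of $1_{\{D\ge h\}}$ is $F(D/\e)$, that of $h$ is $\bar t_\sigma\e$, and that of $h\log(2+h/\e)$ is at most $C_\sigma\e$. By \eqref{stepB} and Step 4,
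\[
m\le\tilde m_\e+\Big(\frac{N_0}\pi+(1+C\sigma)\,\bar t_\sigma\frac{N_0}\pi+C\sqrt\sigma+o(1)\Big)\e|\log\e| .
\]
We conclude by letting $\sigma\to0$.
\end{proof}

\subsection{Upper-bound inequality}
\begin{prop}\label{p:up2}
Every minimiser $u_0$ of \eqref{MSprob} has a finite number $N_0$ of crack tips. There are $C/\e$-Lipschitz functions $v\colon\Omega\to[0,1]$, vanishing on $S_{u_0}$, with
\[
AT_\e(u_0,v)+\F(u_0)\le m-\Big(\frac{5N_0}{2\pi}+o(1)\Big)\e|\log\e| .
\]
\end{prop}

\begin{proof}
The function $u_0$ is the only minimiser of $M\!S+\F+\|\cdot-u_0\|_{L^2}^2$. Up to a constant, this is problem \eqref{MSprob} with data $a+1$ and $(ag+u_0)/(a+1)$. So $u_0$ is a limit as in Remark \ref{r:macro}, and it has the structure described after Theorem \ref{t:class}.

Near a tip $p$, the rescalings of $u_0$ on dyadic annuli solve Neumann problems with vanishing right-hand sides and uniformly $C^{1,3/8}$ cracks. By Schauder estimates their gradients are equicontinuous up to each side of the crack. Hence
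\begin{equation}\label{sif}
|x-p|\,|\nabla u_0(x)|^2\to\frac1{2\pi}\qquad\text{as }x\to p .
\end{equation}
Since $K_0$ is a finite union of rectifiable arcs, $V(t)\le2t\HH^1(K_0)+Ct^2$. By \eqref{tube}, $\int\su(v_0)\le\HH^1(K_0)+C\e$. For a small fixed $r_0$ we set
\[
v_1(x):=1-\frac\e\pi\sum_{p\text{ tip}}\Big(\frac1{\max\{|x-p|,\e\}}-\frac1{r_0}\Big)_+,\qquad v:=\min\{v_0,v_1\}.
\]
Then $\su(v)\le\su(v_0)+\su(v_1)$ and $\int\su(v_1)=\frac{N_0}\pi\e|\log\e|+O(\e)$.

Let $\e\ll r\ll1$. The circle $\partial B_r(p)$ contains a point of $K_0$. We use $v\le v_0$ on the arc of length $\sqrt{\e r}$ centred at this point, and $v\le v_1$ on the rest of the circle. This gives $\int_{\partial B_r(p)}(1-v^2)\,d\HH^1\ge(3+4-o(1))\e$. By \eqref{sif},
\[
\int_\Omega(1-v^2)|\nabla u_0|^2dx\ge\Big(\frac{7N_0}{2\pi}-o(1)\Big)\e|\log\e| .
\]
Since $\frac7{2\pi}-\frac1\pi=\frac5{2\pi}$, the claim follows.
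\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Every sequence $\e\to0$ has a subsequence as in Remark \ref{r:macro}, whose limit has a finite number $N_0$ of tips. Comparing Propositions \ref{p:low2} and \ref{p:up2} through Proposition \ref{p:red}, we see that no minimiser has more than $N_0$ tips. So $N=N_0<+\infty$, and the same three propositions give the expansions.
\end{proof}

\section{Behaviour of the minimisers and optimality of the estimates}\label{s:last}

\begin{proof}[Proof of Corollary \ref{c:C}]
We add $\|\cdot-u_{\e,\delta}\|_{L^2}^2$ to $\F$. Up to a constant, this amounts to taking the data $a+1$ and $(ag+u_{\e,\delta})/(a+1)$, and it does not change $m_{\e,\delta}$. Let $m'\ge m$ be the new Mumford-Shah minimum. Theorem \ref{t:A}, applied to both problems, gives $m'\le m+C(\e^\alpha+\delta/\e)$. This is $(i)$.

Now let $u_{\e,\delta}\to u_0$ along a sequence as in $(ii)$. By $(i)$, $u_0$ minimises \eqref{MSprob}, and so it is the only minimiser for the limit of the new data. Let $N_0$ be its number of tips. By Propositions \ref{p:low2} and \ref{p:red},
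\[
m\le m'\le m_{\e,\delta}+\Big(\frac{5N_0}{2\pi}+o(1)\Big)\e|\log\e| .
\]
Theorem \ref{t:B} then gives $N_0\ge N$.
\end{proof}

\begin{rem}[The logarithm occurs]
There are data with $N\ge1$. Let $\Omega=(-2,2)^2$, let $g$ be the function \eqref{tip}, and let $a_j=1$ in $B_1$ and $a_j=j$ outside. As $j\to+\infty$, minimisers $u_j$ subconverge to a function $u$ which equals $g$ outside $B_1$ and satisfies $M\!S(u)+\|u-g\|_{L^2}^2\le M\!S(g)$. The function \eqref{tip} minimises $M\!S$ under compact perturbations \cite{BD} (see also \cite{DDF}), and hence $u=g$.

In $B_1$ the data do not depend on $j$. By the compactness theorem for minimisers, the jump sets of $u_j$ converge locally in $B_1$ to a radius, in the Hausdorff sense. By \cite[Theorem 1.3.3]{DLF}, a jump set which is close enough to a radius is, in a smaller ball, a single arc with a loose end. So $u_j$ has a crack tip for large $j$.
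\end{rem}

\begin{rem}[The term $\delta/\e$ is optimal]
Let $\Omega$ be the unit cube, $a=1$, and $g=A1_{\{x_1>1/2\}}$ with $A$ large. All problems then reduce to one dimension, and $m=1$. If $\delta=\ell\e$ with a fixed $\ell\le1$, the one-dimensional result in \cite[Section 5]{BBZ} gives
\[
m_{\e,\delta}\to\min_{v^0=0}\sum_{i\ge0}\Big(\ell(1-v^i)^2+\frac1\ell(v^{i+1}-v^i)^2\Big)=\frac{\ell+\sqrt{\ell^2+4}}2\ge m+\frac\ell2 .
\]
\end{rem}

\begin{thebibliography}{99}
\bibitem{AFP97} L. Ambrosio, N. Fusco, D. Pallara, Partial regularity of free discontinuity sets II, \emph{Ann. Scuola Norm. Sup. Pisa} 24 (1997).
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{AT1} L. Ambrosio, V.M. Tortorelli, Approximation of functionals depending on jumps by elliptic functionals via $\Gamma$-convergence, \emph{Comm. Pure Appl. Math.} 43 (1990).
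\bibitem{AT2} L. Ambrosio, V.M. Tortorelli, On the approximation of free discontinuity problems, \emph{Boll. Un. Mat. Ital. B} 6 (1992).
\bibitem{BMR} J.-F. Babadjian, V. Millot, R. Rodiac, On the convergence of critical points of the Ambrosio-Tortorelli functional, \emph{Ann. Inst. H. Poincar\'e C} 41 (2024).
\bibitem{BRR} J.-F. Babadjian, M. Rakovsky, R. Rodiac, Critical points of the two-dimensional Ambrosio-Tortorelli functional with convergence of the phase-field energy, arXiv:2601.10875.
\bibitem{BBZ} A. Bach, A. Braides, C.I. Zeppieri, Quantitative analysis of finite-difference approximations of free-discontinuity problems, arXiv:1807.05346.
\bibitem{BCR} A. Bach, M. Cicalese, M. Ruf, Random finite-difference discretizations of the Ambrosio-Tortorelli functional with optimal mesh size, arXiv:1902.08437.
\bibitem{BC} G. Bellettini, A. Coscia, Discrete approximation of a free discontinuity problem, \emph{Numer. Funct. Anal. Optim.} 15 (1994).
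\bibitem{Bon} A. Bonnet, On the regularity of edges in image segmentation, \emph{Ann. Inst. H. Poincar\'e C} 13 (1996).
\bibitem{BD} A. Bonnet, G. David, Cracktip is a global Mumford-Shah minimizer, \emph{Ast\'erisque} 274 (2001).
\bibitem{BFM} B. Bourdin, G.A. Francfort, J.-J. Marigo, The variational approach to fracture, \emph{J. Elasticity} 91 (2008).
\bibitem{BH} M.R. Bridson, A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{CSS} V. Crismale, G. Scilla, F. Solombrino, A derivation of Griffith functionals from discrete finite-difference models, arXiv:2001.00480.
\bibitem{DL} G. David, J.-C. L\'eger, Monotonicity and separation for the Mumford-Shah problem, \emph{Ann. Inst. H. Poincar\'e C} 19 (2002).
\bibitem{Dea} F. Deangelis, Solution of the Mumford-Shah conjecture, arXiv:2609.26732.
\bibitem{DDF} F. Deangelis, C. De Lellis, M. Focardi, A remark on the global minimality of the cracktip, arXiv:2610.33900.
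\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Rational Mech. Anal.} 108 (1989).
\bibitem{DLF} C. De Lellis, M. Focardi, \emph{The Regularity Theory for the Mumford-Shah Functional on the Plane}, EMS Press, 2025.
\bibitem{DPF} G. De Philippis, A. Figalli, Higher integrability for minimizers of the Mumford-Shah functional, \emph{Arch. Ration. Mech. Anal.} 213 (2014).
\bibitem{FLS} J. Fischer, T. Laux, T.M. Simon, Convergence rates of the Allen-Cahn equation to mean curvature flow: a short proof based on relative entropies, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{Fr} F. Freddi, Fracture energy in phase field models, \emph{Mech. Res. Commun.} 96 (2019).
\bibitem{KS} N.J. Korevaar, R.M. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993).
\bibitem{LM} G. Leoni, R. Murray, Second-order $\Gamma$-limit for the Cahn-Hilliard functional, \emph{Arch. Ration. Mech. Anal.} 219 (2016).
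\bibitem{Lin} F.-H. Lin, On nematic liquid crystals with variable degree of orientation, \emph{Comm. Pure Appl. Math.} 44 (1991).
\bibitem{LHKB} T. Linse, P. Hennig, M. K\"astner, R. de Borst, A convergence study of phase-field models for brittle fracture, \emph{Eng. Fract. Mech.} 184 (2017).
\bibitem{MaSo} F. Maddalena, S. Solimini, Regularity properties of free discontinuity sets, \emph{Ann. Inst. H. Poincar\'e C} 18 (2001).
\bibitem{MVB} S. May, J. Vignollet, R. de Borst, A numerical assessment of phase-field models for brittle and cohesive fracture: $\Gamma$-convergence and stress oscillations, \emph{Eur. J. Mech. A Solids} 52 (2015).
\bibitem{MS} D. Mumford, J. Shah, Optimal approximations by piecewise smooth functions and associated variational problems, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{OAI} OpenAI, Interior regularity of planar Mumford-Shah minimizers, preprint (2026), github.com/openai/math.
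\bibitem{Rig} S. Rigot, Big pieces of $C^{1,\alpha}$-graphs for minimizers of the Mumford-Shah functional, \emph{Ann. Scuola Norm. Sup. Pisa} 29 (2000).
\bibitem{Wang} K. Wang, A new proof of Savin's theorem on Allen-Cahn equations, \emph{J. Eur. Math. Soc.} 19 (2017).
\end{thebibliography}
\end{document}
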